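\documentclass{article}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\cG}{{\cal G}}
\newcommand{\cH}{{\cal H}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cP}{{\cal P}}
\newcommand{\cY}{{\cal Y}}
\newcommand{\Frs}{F_{\rm RS}}
\newcommand{\av}[1]{\langle #1\rangle}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\supp}{supp}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\numberwithin{equation}{section}

\begin{document}

\title{Analyticity and the order of the de Almeida--Thouless transition for the
Sherrington--Kirkpatrick model in a field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that in a non-zero external field the de Almeida--Thouless line is the only phase
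transition of the Sherrington--Kirkpatrick model: off this line the free energy is real-analytic.
At each point of the line the transition is exactly of third order, and we find its amplitude.
The proof uses Lopatto's description of the Parisi measure. For all mixed $p$-spin models we show
that the Parisi measure has an analytic density in the interior of its support, and that in a field the
free energy stays analytic while the measure keeps the same finite pattern of atoms and intervals.
\end{abstract}

\setcounter{section}{-1}

\section{Introduction}\label{s0}

Consider the free energy of a mean-field Ising spin glass:
$$
F(\beta,h)=\lim_{N\to\infty}\frac1N\,\E\log\sum_{\sigma\in\{-1,1\}^N}
\exp\Big(\beta H_N(\sigma)+h\sum_i\sigma_i\Big),\qquad \beta>0,\;\; h\in\R .
$$
Here $H_N$ is the centred Gaussian field with covariance $N\xi(\sigma\cdot\sigma'/N)$, where
$$
\xi(q)=\sum_{p\ge2}c_pq^p\not\equiv0,\qquad c_p\ge0,\quad \sum 2^pc_p<\infty .
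$$
Our main case is the Sherrington--Kirkpatrick (SK) model, $\xi(q)=q^2/2$. The function $F$ is even in $h$.

Let $T=\beta^2\xi'(1)$ and let $Q:[0,T]\to[0,1]$ be the inverse of $q\mapsto\beta^2\xi'(q)$. For the SK model
$Q(t)=t/\beta^2$. We encode a probability measure $\mu$ on $[0,1]$ by the order parameter
$\gamma(t)=\mu([0,Q(t)])$ and solve
\begin{equation}\label{01}
u_t+\tfrac12\big(u_{xx}+\gamma(t)u_x^2\big)=0,\qquad u(T,x)=\log\cosh x .
\end{equation}
The Parisi formula \cite{Gue, Tal06a, Pan14} states that
\begin{equation}\label{02}
F(\beta,h)=\min_\mu\cP(\gamma),\qquad \cP(\gamma)=\log2+u(0,h)-\frac12\int_0^TQ\gamma\,dt .
\end{equation}
The minimiser is unique \cite{AC15b} and is called the Parisi measure.

For the SK model with $h>0$ let $z$ be a standard Gaussian variable, and let $q$ be the solution of
$$
q=\E\tanh^2Y,\qquad Y=h+\beta\sqrt q\,z ,
$$
which is unique by \cite[Proposition~1.3.8]{Tal11}. Set
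$$
\alpha=\beta^2\,\E\sech^4Y,\qquad \Frs=\log2+\E\log\cosh Y+\tfrac14\beta^2(1-q)^2 .
$$
The curve $\alpha(\beta,h)=1$ is the de Almeida--Thouless (AT) line \cite{AT}. The form of the Parisi measure on both
sides of it was recently found by Lopatto.

\begin{proposition}\label{pL}
Let $\mu$ be the Parisi measure of the SK model with $h>0$.

a) {\rm\cite[Theorem~1.1]{Lop26a}} If $\alpha\le1$, then $F=\Frs$ and $\mu=\delta_q$.

b) {\rm\cite{Ton}, \cite[Theorem~1.1]{Lop26b}} If $\alpha>1$, then
$$
\mu=w_-\delta_{q_-}+\rho(s)\,1_{(q_-,q_+)}\,ds+w_+\delta_{q_+},\qquad 0<q_-<q_+<1,
$$
where $w_->0$, $w_+>3/8$, and $\rho$ is smooth and positive on $[q_-,q_+]$.
\end{proposition}

This describes $\mu$ for each fixed $(\beta,h)$, but not its dependence on the parameters. Two questions about the phase
diagram remain. Does $F$ have further singularities inside the glass phase $\alpha>1$? What is the order of the transition on
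the AT line? Physicists expect the order to be three. This goes back to Parisi and Toulouse \cite{PaT}, and was derived by
Crisanti, Rizzo and Temesv\'ari \cite{CRT} from formal expansions of Parisi's solution. On the rigorous side,
$F$ is differentiable in $\beta$ by the work of Talagrand and Panchenko \cite{Tal06b, Pan08}, and its behaviour as $h\to0$ was found by Pei \cite{Pei}.
We know of no proof that $F$ is even $C^2$ in the region $\alpha\ge1$. Here we answer both questions. Denote
\begin{equation}\label{03}
A_*=4\,\E\big[\tanh^2Y\sech^4Y\big],\qquad B_*=\E\sech^6Y .
\end{equation}

\begin{theorem}\label{t01}
Consider the SK model with $\beta>0$, $h>0$.

i) The free energy is real-analytic in $(\beta,h)$ off the AT line. In the region $\alpha>1$ the functions $q_\pm$ and $w_\pm$ are real-analytic as well.

ii) Near each point of the AT line the functions $\alpha$ and $\Frs$ are real-analytic, $d\alpha\ne0$, and
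\begin{equation}\label{04}
F=\Frs-\kappa\,\big(\max\{\alpha-1,0\}\big)^3
\end{equation}
with a $C^\infty$-function $\kappa(\beta,h)$. On the line $0<A_*<2B_*$ and
$$
\kappa=\frac1{12\,\beta^6A_*(2B_*-A_*)}\,.
$$
So $F$ is $C^2$ across the line, and its third transversal derivative jumps.
\end{theorem}

Assertion i) is a case of a result for arbitrary $\xi$. We say that $\mu$ has a \emph{finite pattern} if
$\supp\mu\subset(0,1)$ is a finite disjoint union of points and closed intervals, and both ends of each interval are atoms of $\mu$.
The pattern is the list which tells, from left to right, whether a component is a point or an interval.

\begin{theorem}\label{t02}
Let $\xi$ be any mixture as above.

i) Suppose that the Parisi measure has the same finite pattern for all $(\beta,h)$ in an open set $\Lambda\subset(0,\infty)^2$.
Then $F$, and the positions and masses of the atoms, are real-analytic in $\Lambda$.

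ii) For all $\beta$ and $h$, the Parisi measure has a real-analytic density on each open interval contained in its support.
\end{theorem}

The second assertion improves the $C^\infty$-regularity obtained by Auffinger and Chen \cite[Theorem~2]{AC15a}.
Theorem~\ref{t01} relies on Proposition~\ref{pL}, and so on the preprints \cite{Lop26a, Lop26b}. Theorem~\ref{t02} does not.

The first assertions of both theorems are proved in Section~\ref{s1}, and the second ones in Section~\ref{s2}. We cut the time axis of
\eqref{01} into blocks, rescale each block to $[0,1]$, and regard the lengths of the blocks as complex parameters. To deduce analyticity
from the dependence of a solution on such auxiliary parameters is a known technique for evolution equations, see Angenent \cite{Ang} and Kuksin and
Nadirashvili \cite{KN}. The non-degeneracy which it requires comes here from a quantitative form of the convexity argument in \cite{AC15b}.
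On the AT line the block shrinks to a point, and this limit needs a separate analysis. In Section~\ref{s3} we find all the points
of the half-plane $\beta>0$ where the SK free energy is not analytic. The facts on heat equations with complex time which we use
are proved in the appendix.

\section{Global results: phases with a fixed pattern}\label{s1}

\subsection{Single order parameter.}\label{s11}
Let $\cG$ be the set of all measurable functions $\gamma:[0,T]\to[0,1]$, monotone or not. Denote by $C^k_b$ the space of
functions on $\R$ whose derivatives of order $\le k$ are bounded and uniformly continuous. For $\gamma\in\cG$ the function $v=u_x$ solves
\begin{equation}\label{11}
v_t+\tfrac12v_{xx}+\gamma vv_x=0,\qquad v(T)=\tanh .
\end{equation}
It defines the diffusion
$$
dX_t=\gamma(t)v(t,X_t)\,dt+dW_t,\qquad X_0=h,
$$
where $W$ is a Brownian motion, and the process $M_t=v(t,X_t)$. For $t>0$ the variable $X_t$ has a positive density $p(t)\in L^1(\R)$ by Girsanov's theorem.
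We extend $\gamma$ by $1$ for $t>T$. Since $\tanh$ is a stationary solution of \eqref{11} when $\gamma=1$, the objects $v,X,p$ depend only on
the extended $\gamma$ and on $h$.

For a polynomial $\Phi$ in $v,v_x,v_{xx},\dots$ let $\av\Phi(t)$ be the expectation of its value at $(t,X_t)$. We abbreviate
$$
\Gamma=\av{v^2},\quad S=\av{v_x^2},\quad A=\av{v_{xx}^2},\quad B=\av{v_x^3},\qquad D=\Gamma-Q .
$$
The following properties are standard, see \cite{AC15a, AC15b, JT16}.

\smallskip
(P1) The function $v$ is odd in $x$, $|v|\le1$ and $v_x>0$. For each $k$ it is bounded in $C([0,T];C^k_b)$, uniformly in $\gamma$. In particular, $S,B>0$.

(P2) The process $M$ is a martingale, $dM=v_x\,dW$. For each $\Phi$ there are polynomials $\Phi_0,\Phi_1$ such that $\av\Phi$ is Lipschitz and
\begin{equation}\label{12}
\av\Phi'=\av{\Phi_0}+\gamma\av{\Phi_1}.\qquad\text{In particular,}\quad \Gamma'=S,\quad S'=A-2\gamma B .
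\end{equation}

(P3) If $\gamma_i\to\gamma$ in $L^1$ and $h_i\to h$, then $u_i(0,h_i)\to u(0,h)$ and $\av\Phi_i\to\av\Phi$ uniformly.
\smallskip

They are usually stated for monotone $\gamma$, but monotonicity is not needed. Indeed, $v$ is constructed from Duhamel's formula, and $|v|\le1$ by the maximum principle.
The bounds on derivatives and (P3) follow from Gronwall's inequality. The function $v_x$ solves a linear parabolic equation with
positive terminal data, and (P2) is It\^o's formula.

Set $R(x,y)=\log\cosh(x+y)-\log\cosh x-y\tanh x\ge0$.

\begin{lemma}\label{l1}
Let $\gamma,\tilde\gamma\in\cG$, and let $\Gamma,\tilde\Gamma$ correspond to them, with the same $h$. Then
$$
\frac12\int_0^T(\tilde\gamma-\gamma)(\tilde\Gamma-\Gamma)\,dt\ge\E R(X_T,Z),\qquad Z=\int_0^T(\tilde\gamma-\gamma)M_t\,dt .
$$
\end{lemma}
\begin{proof}
Let $\hat X_t=h+\int_0^t\tilde\gamma M\,ds+W_t$, so that $\hat X_T=X_T+Z$. By \eqref{01} the drift of $\tilde u(t,\hat X_t)$ is
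$\tilde\gamma(M\tilde v-\frac12\tilde v^2)\le\frac12\tilde\gamma M^2$, with equality if $\tilde\gamma=\gamma$. Hence
$$
\tilde u(0,h)-u(0,h)\ge\E\big[\log\cosh(X_T+Z)-\log\cosh X_T\big]-\frac12\int_0^T(\tilde\gamma-\gamma)\Gamma\,dt .
$$
As $M$ is a martingale and $M_T=\tanh X_T$, we have $\E[Z\tanh X_T]=\int(\tilde\gamma-\gamma)\Gamma\,dt$. So
\begin{equation}\label{13}
\tilde u(0,h)-u(0,h)\ge\frac12\int_0^T(\tilde\gamma-\gamma)\Gamma\,dt+\E R(X_T,Z).
\end{equation}
Exchange $\gamma$ and $\tilde\gamma$ in \eqref{13}, drop the last term, and add the result to \eqref{13}.
\end{proof}

The same two inequalities and (P3) give the known formula for the first variation along a segment $\gamma_\theta=\gamma+\theta\eta$ in $\cG$:
\begin{equation}\label{14}
\frac d{d\theta}\,\cP(\gamma_\theta)=\frac12\int_0^T\eta\,D_\theta\,dt .
\end{equation}
Now let $\gamma$ be the minimiser in \eqref{02}. By \eqref{14} every point of $\supp d\gamma$ minimises the function $t\mapsto\int_t^TD\,ds$, see
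\cite{Che, JT17}. Therefore
\begin{equation}\label{15}
D=0,\quad D'\le0\qquad\text{on }\ \supp d\gamma\cap(0,T).
\end{equation}
On an open interval contained in $\supp d\gamma$ we get $D''=0$, so there
\begin{equation}\label{16}
\gamma=f:=\frac{A-Q''}{2B}\,.
\end{equation}
The function $f$ is continuous on $(0,T)$. Since $\gamma$ is monotone, \eqref{16} holds at every point of the interval.

Finally, $\cP$ is continuous in $(\beta,h,\mu)$, the set of measures $\mu$ is weakly compact, and the minimiser is unique. Hence
\begin{equation}\label{17}
\text{the minimiser $\gamma$ is an $L^1$-continuous function of $\lambda=(\beta,h)$.}
\end{equation}

\subsection{Families of order parameters.}\label{s12}
Assume that at a point $\lambda^0$ the Parisi measure has a finite pattern. By \eqref{16} there are no atoms inside the intervals of the support. So the minimiser has jumps
$w_1,\dots,w_n>0$ at some points $0<t_1<\dots<t_n<T$, and no other jumps. It vanishes for $t<t_1$ and equals $1$ for $t\ge t_n$.
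Let $J$ be the set of indices $j$ with $[t_j,t_{j+1}]\subset\supp d\gamma$. These segments are disjoint. The other intervals $(t_j,t_{j+1})$ are gaps, on which $\gamma$ is
constant. The remaining $n-2|J|$ points $t_j$, which are not ends of the segments, will be called isolated.

Consider the Banach space $\cY$ of vectors
$$
y=(t_1,\dots,t_n;\,m_1,\dots,m_{n-1}),\qquad m_j\in C[0,1]\ \text{ if } j\in J,\quad m_j\in\R\ \text{ if } j\notin J .
$$
Put $\ell_j=t_{j+1}-t_j$. Define $\gamma_y$ to be $0$ for $t<t_1$, to be $1$ for $t\ge t_n$, and set
$$
\gamma_y(t_j+\ell_j\tau)=m_j(\tau),\qquad 0\le\tau<1 .
$$
The minimiser at $\lambda^0$ is $\gamma_{y^0}$ for some $y^0\in\cY$. Since $w_1,w_n>0$, we have $\gamma_y\in\cG$ for all $(\lambda,y)$ close to $(\lambda^0,y^0)$.
For such $(\lambda,y)$ we calculate $D$ from $\gamma_y$ and denote by $\Psi(\lambda,y)$ the following collection:
\begin{equation}\label{18}
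\begin{aligned}
&D(t_j),\quad D'(t_j),\quad \tau\mapsto D''(t_j+\ell_j\tau) &&\text{for } j\in J,\\
&\textstyle\int_{t_j}^{t_{j+1}}D\,dt &&\text{for each gap},\\
&D(t_j) &&\text{for each isolated } t_j .
\end{aligned}
\end{equation}
Here $D''=A-2m_jB-Q''$ is regarded as an element of $C[0,1]$. The collection consists of $|J|$ functions and $2n-1-|J|$ numbers, exactly as $y$ does.
So $\Psi$ takes values in $\cY$. The optimality conditions of Section~\ref{s11} give $\Psi(\lambda^0,y^0)=0$.

\begin{lemma}\label{l2}
Near $(\lambda^0,y^0)$ the mappings $\Psi$ and $(\lambda,y)\mapsto\cP(\gamma_y)$ are analytic. The operator $d_y\Psi(\lambda^0,y^0)$ is Fredholm of index zero.
\end{lemma}
\begin{proof}
We have $v(t_n)=\tanh$, and $p(t_1)$ is the Gaussian density with mean $h$ and variance $t_1$, which is an analytic $L^1$-valued function of $(h,t_1)$.
Apply Lemma~\ref{lA1}.i) to the blocks $[t_j,t_{j+1}]$, first from right to left for $v$, and then from left to right for $p$. We get that on each block, as functions of $\tau$,
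$$
v\in C([0,1];C^k_b),\qquad p\in C([0,1];L^1),\qquad \av\Phi\in C[0,1]
$$
depend analytically on $(\lambda,y)$. The function $Q$ is analytic in $(t,\beta)$ for $0<t\le T$. So $\Psi$ is analytic. Since $v(t,0)=0$ and $\gamma_y=0$ for $t<t_1$, eq.~\eqref{01} gives
\begin{equation}\label{19}
u(0,h)=\frac12\int_{t_1}^Tv_x(t,0)\,dt+\int_\R p(t_1,x)\int_0^xv(t_1,x')\,dx'\,dx .
\end{equation}
As $p(t_1)$ is Gaussian, this is analytic in $(\lambda,y)$, and so is $\cP(\gamma_y)$.

By \eqref{12}, on each block $A$ and $B$ are analytic mappings with values in $C^1[0,1]$. Hence their differentials are compact as operators into $C[0,1]$.
Up to a compact operator, $d_y\Psi$ thus multiplies the functional components of $y$ by $-2B<0$ and keeps the scalar components unchanged. The latter operator is invertible.
\end{proof}

\begin{lemma}\label{l3}
The operator $d_y\Psi(\lambda^0,y^0):\cY\to\cY$ is an isomorphism.
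\end{lemma}
\begin{proof}
By Lemma~\ref{l2} it suffices to show that any vector $\dot y=(\dot t_j;\dot m_j)$ in the kernel vanishes. We keep $\lambda=\lambda^0$. For small $\e>0$ we mark by the index $\e$ the objects
corresponding to $y^0+\e\dot y$, and write those for $y^0$ without an index. All the quantities \eqref{18} for $D_\e$ are $O(\e^2)$.

Let $\eta_\e=\gamma_\e-\gamma$, and let $I_j$ be the segment between $t_j$ and $t_j+\e\dot t_j$. Outside these segments $\eta_\e=O(\e)$, so $\|\eta_\e\|_{L^1}=O(\e)$.
In the $O(\e)$-vicinity of $[t_1,t_n]$ the functions $D_\e''$ are uniformly bounded, and $D_\e-D=O(\e)$ in $C^1$ by the proof of Lemma~\ref{l2}. We claim that
\begin{equation}\label{110}
\int_0^T\eta_\e(D_\e-D)\,dt\le C\e^3 .
\end{equation}
There are three kinds of contributions to the integral.

If $j\in J$, then $D_\e,D_\e',D''_\e$ are $O(\e^2)$ on the $j$-th perturbed block. So $D_\e=O(\e^2)$ on $[t_j,t_{j+1}]\cup I_j\cup I_{j+1}$. The same holds for $D$, and this set contributes $O(\e^3)$.

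Let $(t_j,t_{j+1})$ be a gap. On its part outside $I_j\cup I_{j+1}$ the function $\eta_\e$ equals the constant $\e\dot m_j$. The integrals of $D_\e$ and $D$ over their own gaps are $O(\e^2)$, and by \eqref{15} both functions are $O(\e)$
on $I_j\cup I_{j+1}$. So this part also contributes $O(\e^3)$.

If $t_j$ is isolated, then $D(t_j)=0$ and $D_\e(t_j+\e\dot t_j)=O(\e^2)$. Hence
$$
D_\e-D=-\e\dot t_jD'(t_j)+O(\e^2)\ \ \text{on } I_j,\qquad \int_{I_j}\eta_\e\,dt=-\e\dot t_jw_j+O(\e^2).
$$
The contribution of $I_j$ is $\e^2\dot t_j^2w_jD'(t_j)+O(\e^3)$, where $D'(t_j)\le0$ by \eqref{15}. This proves \eqref{110}.

As $\e\to0$, the measures $\e^{-1}\eta_\e\,dt$ converge weakly to
$$
\eta=\sum_{j<n}\dot m_j\Big(\frac{t-t_j}{\ell_j}\Big)1_{(t_j,t_{j+1})}\,dt-\sum_{j\le n}w_j\dot t_j\,\delta_{t_j}.
$$
The paths of $M$ are continuous, so $\e^{-1}\int\eta_\e M\,dt\to\dot Z:=\int M\,d\eta$ almost surely. Since $D_\e-D=\Gamma_\e-\Gamma$, Lemma~\ref{l1}, \eqref{110} and Fatou's lemma imply that
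$\E[\dot Z^2\sech^2X_T]=0$. That is, $\dot Z=0$. But
$$
\dot Z=M_0\,\eta([0,T])+\int_0^T\eta([t,T])\,dM_t,\qquad {\rm Var}\,\dot Z=\int_0^T\eta([t,T])^2S(t)\,dt .
$$
Therefore $\eta([t,T])=0$ for almost all $t$. As $\eta$ is supported in $(0,T)$, it vanishes. Since all $w_j$ are positive, $\dot y=0$.
\end{proof}

\subsection{Analyticity of the free energy.}\label{s13}
By Lemmas~\ref{l2} and \ref{l3} and the analytic implicit function theorem, near $(\lambda^0,y^0)$ the zeros of $\Psi$ form the graph of an analytic mapping of $\lambda$.
Assume that the pattern is the same for all $\lambda$ near $\lambda^0$. Then the minimiser at $\lambda$ is $\gamma_{y(\lambda)}$ for some $y(\lambda)\in\cY$, and the
quantities \eqref{18} vanish for it. To see that $y(\lambda)$ lies on the graph we must check that $y(\lambda)\to y^0$ as $\lambda\to\lambda^0$.

Let $\lambda^i\to\lambda^0$. Passing to a subsequence, we may assume that the points $t_j(\lambda^i)$ converge to some $t_1^*\le\dots\le t_n^*$, and that the constants $m_j(\lambda^i)$, $j\notin J$, converge.
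By \eqref{17} and (P3) the functions $f$ from \eqref{16} converge locally uniformly in $(0,T)$. So between consecutive points $t_j^*$ the limit $\gamma_{y^0}$ equals either a constant or $f$. It vanishes before $t_1^*$ and equals $1$ after $t_n^*$.
Thus all its $n$ jumps are among the $n$ points $t_j^*$, and $t_j^*=t_j(\lambda^0)$ for every $j$. It follows that $m_j(\lambda^i)\to m_j(\lambda^0)$, uniformly on $[0,1]$ if $j\in J$.

Hence $y(\lambda)$ is analytic, and by Lemma~\ref{l2} so is $F=\cP(\gamma_{y(\lambda)})$. The atoms of $\mu$ lie at the points $Q(t_j)$ and have masses $m_j(0)-m_{j-1}(1)$, where $m_0=0$ and $m_n=1$. We arrive at

\begin{theorem}\label{t1}
If the Parisi measure has the same finite pattern for all $\lambda$ in an open set, then in this set $F$ and $y(\lambda)\in\cY$ are analytic, together with the positions and masses of the atoms.
\end{theorem}

This is Theorem~\ref{t02}.i). By Proposition~\ref{pL}, for the SK model the pattern is one point in the open set $\{\alpha<1\}$ and one interval in the open set $\{\alpha>1\}$. So Theorem~\ref{t01}.i) follows.

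\section{Local results}\label{s2}

\subsection{Interior of the support.}\label{s21}
Here $\xi,\beta,h$ are arbitrary and fixed, and $\gamma$ is the minimiser. Let $c_0$ be an interior point of $\supp d\gamma$. Take a small $r>0$ and set $a=c_0-r$, $b=c_0+r$.
We freeze the functions $v(b)\in C^2_b$ and $p(a)\in L^1$, and cut $[a,b]$ at a point $c$, which is allowed to be complex, $|c-c_0|<r/2$. The two blocks have the lengths
$\ell_1=c-a$ and $\ell_2=b-c$, with $|\arg\ell_j|<\pi/6$.

Take any pair $m=(m_1,m_2)$ of continuous complex functions on $[0,1]$ with sup-norm $\|m\|<2$. Using Lemma~\ref{lA1}.ii), we solve the equation for $v$ through the two blocks, starting from $v(b)$. Then we solve the
equation for $p$, starting from $p(a)$. On each block put $A=\int v_{xx}^2p\,dx$, $B=\int v_x^3p\,dx$, and define
$$
\cN(c,m)=\frac{A-Q''}{2B}\in C[0,1]\times C[0,1],
$$
where $Q''$ is evaluated at $a+\ell_1\tau$ and $c+\ell_2\tau$ respectively.

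As $r\to0$, the frozen data converge to $v(c_0)$ and $p(c_0)$. By \eqref{a4} the solutions on the two blocks then converge to $v(c_0)$ in $C_b^2$ and to $p(c_0)$ in $L^1$, uniformly in $c$, $m$ and $\tau$.
So for small $r$ the mapping $\cN$ is holomorphic and differs from the constant $f(c_0)=\gamma(c_0)\in[0,1]$ by less than $1/4$. By Lemma~\ref{lA2} it has a unique fixed point $m(c)$ with $\|m(c)\|\le3/2$, and $m(c)$ is holomorphic in $c$.

For real $c$, relation \eqref{16} says that the rescaled restrictions of $\gamma$ to $[a,c]$ and $[c,b]$ form a fixed point of $\cN(c,\cdot)$. So they equal $m(c)$, and
$$
\gamma(c)=m_1(c)\big|_{\tau=1}.
$$
The right-hand side is analytic in $c$. Since $\mu([0,s])=\gamma(\beta^2\xi'(s))$, we obtain Theorem~\ref{t02}.ii):

\begin{theorem}\label{t2}
The distribution function of a Parisi measure is real-analytic in the interior of its support.
\end{theorem}

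\subsection{Vicinity of the AT line.}\label{s22}
Now we turn to the SK model, where $Q=t/\beta^2$. For $t>0$ write $\E_t\phi=\E\phi(h+\sqrt t\,z)$ and set
$$
g(t)=\E_t\tanh^2,\qquad s(t)=\E_t\sech^4,\qquad \omega(t)=\E_t[\tanh^2\sech^2]>0,
$$
$$
A_*(t)=\E_t(\tanh'')^2,\qquad B_*(t)=\E_t\sech^6,\qquad m_*(t)=\frac{A_*(t)}{2B_*(t)}>0 .
$$
These functions are analytic in $(t,h)$. From the heat equation we find that
\begin{equation}\label{21}
g'=s-2\omega,\qquad s'=A_*+\E_t[\tanh'\tanh'''].
\end{equation}
The number $t_*=\beta^2q$ is the unique solution of $g(t)=t/\beta^2$, and $\alpha=\beta^2s(t_*)$. When the argument of $A_*$, $B_*$ or $m_*$ is omitted, it is $t_*$, in agreement with \eqref{03}.

Fix a point $\lambda^0=(\beta_0,h_0)$ of the AT line, and let $t_0=t_*(\lambda^0)$. At this point $g'-\beta^{-2}=-2\omega\ne0$. So $t_*$, $\alpha$ and $\Frs$ are analytic near $\lambda^0$.
Since $\beta^2=t_*/g(t_*)$, the pair $(t_*,h)$ is a system of local coordinates, in which $\alpha=t_*s/g$. The function $\tanh^2x$ increases with $|x|$ and $\sech^4x$ decreases, so $\partial_hs<0<\partial_hg$ for $h>0$. Hence
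$d\alpha\ne0$, and
$$
\e=\alpha-1
$$
can be taken as one of the local coordinates. For $\e>0$ we write the support of $d\gamma$ as $[a,b]=[\beta^2q_-,\beta^2q_+]$, and set $\ell=b-a$.

\begin{lemma}\label{l4}
If $\lambda\to\lambda^0$ with $\e>0$, then $a,b\to t_0$. At $\lambda^0$ we have $m_*\le5/8$.
\end{lemma}
\begin{proof}
By \eqref{17} and Proposition~\ref{pL}.a), the measures $d\gamma$ converge to $\delta_{t_0}$. Their atoms at $b$ are heavier than $3/8$, so $b\to t_0$.
Let $a^*\le t_0$ be a limit point of $a$. Since $D'(a)=0$, by (P3) the function $S$ of the limiting measure satisfies $S(a^*)=\beta_0^{-2}=S(t_0)$.
On $(0,t_0)$ its derivative is $A$, which is positive because $v(t,\cdot)$ is not affine. So $a^*=t_0$. Finally, by \eqref{16} and (P3),
$$
5/8>1-w_+=A(b)/(2B(b))\to m_* . \qedhere
$$
\end{proof}

Next we solve \eqref{16} on a short block, regarding its position and length as free parameters. Let $(a,h)$ vary in a small complex neighbourhood $V$ of $(t_0,h_0)$, and let $\ell$ vary in the sector
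$|\arg\ell|<\pi/4$, $0<|\ell|<r$. Consider \eqref{a2}, \eqref{a3}, where $v_1=\tanh$ and $p_0$ is the Gaussian density with mean $h$ and variance $a$.
As in Section~\ref{s21}, if $V$ and $r$ are small, then on the ball $\|m\|<2$ the mapping $m\mapsto A/(2B)$ is holomorphic and close to the constant $m_*(\lambda^0)\in(0,1)$. By Lemma~\ref{lA2}
the equation
\begin{equation}\label{22}
m=A/(2B),\qquad \|m\|\le3/2,
\end{equation}
has a unique solution, which is holomorphic in $(a,\ell,h)$. For real parameters it is real and takes values in $(0,1)$. So it defines a function $\gamma_{a,\ell,h}\in\cG$, equal to $0$ before $a$, to $m(\tau)$ at $a+\ell\tau$, and to $1$ after $a+\ell$.
By Lemma~\ref{l4} and \eqref{16}, for $\lambda$ near $\lambda^0$ with $\e>0$ the minimiser is one of these functions.

\begin{lemma}\label{l5}
For $\gamma=\gamma_{a,\ell,h}$ the quantities $m\in C[0,1]$, $D(a)$, $D'(a)$ and $\cP(\gamma)$ are $C^\infty$-functions of the real variables $(a,\ell,\beta,h)$, up to the boundary $\ell=0$.
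At $\ell=0$ we have $m=m_*(a)$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lA1}.ii), as $\ell\to0$ in the sector, $v$ stays bounded in each $C_b^k$ and $p$ in $L^1$. So \eqref{a2} and \eqref{a3} can be rewritten as
\begin{equation}\label{23}
\begin{split}
v(\tau)&=\tanh+\,\ell\int_\tau^1\big(\tfrac12v_{xx}+mvv_x\big)\,d\tau',\\
\int\phi\,p(\tau)\,dx&=\int\phi\,p_0\,dx+\ell\int_0^\tau\!\!\int\big(\tfrac12\phi''+mv\phi'\big)p\,dx\,d\tau',\qquad\phi\in C^2_b .
\end{split}
\end{equation}
Say that a quantity has an expansion of order $j$ if it is a polynomial in $\ell$, with bounded holomorphic coefficients in $V$, plus a remainder which is $O(|\ell|^j)$ uniformly in $V$ and in the sector.
We claim that for every $j$ the function $v$ has such an expansion in each space $C([0,1];C^k_b)$, and $p$ has one in $C([0,1];(C_b^{2j})^*)$.

For $j=0$ this is the boundedness. If the claim holds for $j$, then all the averages $\av\Phi=\int\Phi\,p\,dx$ have expansions of order $j$. By \eqref{22} so does $m$, since $B$ is separated from zero.
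We insert these expansions in the right-hand sides of \eqref{23}, with $\phi\in C_b^{2j+2}$. Due to the factor $\ell$ we get the claim for $j+1$.

Thus $m$, $v$, $\Gamma$ and $S$ have expansions of all orders. By Cauchy's estimates in the discs of radius $\ell/2$, for real $\ell>0$ these expansions can be differentiated any number of times in $(a,\ell,h)$.
This proves the smoothness of $m$, $D(a)$ and $D'(a)$. That of $\cP$ follows from \eqref{19}. At $\ell=0$ we have $v=\tanh$ and $p=p_0$, so $m=m_*(a)$.
\end{proof}

It remains to find $a$ and $\ell$ from the two conditions
\begin{equation}\label{24}
D(a)=0,\qquad D'(a)=0 .
\end{equation}
We expand their left-hand sides for an arbitrary $\gamma\in\cG$ which vanishes before $a$ and equals $1$ after $b=a+\ell$. Denote
$$
\delta=\int_a^b(1-\gamma)\,dt,\qquad \bar a=a+\delta .
$$
By (P1), on $[a,b]$ we have $v=\tanh+O(\ell)$ in each $C^k_b$. Since $\tanh\cdot\tanh'=-\frac12\tanh''$, eq.~\eqref{11} then gives
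$$
v(a)=\tanh+\tfrac12\delta\tanh''+O(\ell^2).
$$
The variable $X_a$ is Gaussian. So, using \eqref{21},
\begin{align*}
\Gamma(a)&=g(a)-2\delta\,\omega(a)+O(\ell^2)=g(\bar a)-\delta\,s(\bar a)+O(\ell^2),\\
S(a)&=s(a)+\delta\,\E_a[\tanh'\tanh''']+O(\ell^2)=s(\bar a)-\delta\,A_*(\bar a)+O(\ell^2).
\end{align*}
That is, uniformly in $\gamma$,
\begin{equation}\label{25}
\begin{split}
D(a)&=g(\bar a)-\beta^{-2}\bar a+\delta\big(\beta^{-2}-s(\bar a)\big)+O(\ell^2),\\
D'(a)&=s(\bar a)-\beta^{-2}-\delta\,A_*(\bar a)+O(\ell^2).
\end{split}
\end{equation}

Let us extend the functions from Lemma~\ref{l5} smoothly to $\ell<0$. For $\gamma=\gamma_{a,\ell,h}$ we have $\delta=(1-m_*(a))\ell+O(\ell^2)$. As $m_*<1$, the variables $(\bar a,\delta)$ can replace $(a,\ell)$.
By \eqref{25}, at the point $(\bar a,\delta)=(t_*,0)$ the vector $(D(a),D'(a))$ equals $(0,\beta^{-2}\e)$, and its Jacobian matrix is
$$
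\begin{pmatrix}-2\omega+\beta^{-2}\e&-\beta^{-2}\e\\ s'&-A_*\end{pmatrix}.
$$
This matrix is invertible at $\lambda^0$. So for $\lambda$ near $\lambda^0$ the system \eqref{24} has a unique solution near $(t_0,0)$. It is smooth in $\lambda$, and
\begin{equation}\label{26}
\bar a=t_*+O(\e^2),\qquad \delta=\frac\e{\beta^2A_*}+O(\e^2),\qquad \ell=\frac\delta{1-m_*}+O(\e^2).
\end{equation}
By Lemma~\ref{l4}, for $\e>0$ this solution describes the minimiser. Substituting it in $\cP$ we conclude that
\begin{equation}\label{27}
\text{near $\lambda^0$ the function $F|_{\e>0}$ extends to a $C^\infty$-function $F_+$.}
\end{equation}

\subsection{The cubic term.}\label{s23}
Let $\e>0$ be small and let $\gamma$ be the minimiser. Then $a<t_*<b$ by \eqref{26}. Set
$$
\eta=1_{\{t\ge t_*\}}-\gamma,\qquad \gamma_\theta=\gamma+\theta\eta,\qquad \nu(t)=\int_a^t\eta\,dt' .
$$
The function $\eta$ is supported in $[a,b]$, and $\cP(\gamma_0)=F$, $\cP(\gamma_1)=\Frs$. By \eqref{26},
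$$
\nu(b)=\bar a-t_*=O(\e^2).
$$
So the numbers $\delta$ and $\bar a$ for $\gamma_\theta$ differ from those for $\gamma$ by $O(\e^2)$. Then \eqref{24} and \eqref{25} show that $D_\theta(a)$ and $D_\theta'(a)$ are $O(\e^2)$, uniformly in $\theta\in[0,1]$.

On $[a,b)$ we have $\gamma=m_*+O(\e)$ by Lemma~\ref{l5}. There also $A_\theta=A_*+O(\e)$ and $B_\theta=B_*+O(\e)$, since this holds at $t=a$ and these functions are uniformly Lipschitz. By \eqref{12}, on $[a,b]$
$$
D_\theta''=-2\theta B_*\eta+O(\e),\qquad D_\theta'=-2\theta B_*\nu+O(\e^2),\qquad D_\theta=O(\e^2).
$$
Now we use \eqref{14} and integrate by parts:
$$
\Frs-F=\frac12\int_0^1\Big(\nu(b)D_\theta(b)-\int_a^b\nu D_\theta'\,dt\Big)d\theta=\frac{B_*}2\int_a^b\nu^2\,dt+O(\e^4).
$$
Up to $O(\e^2)$, the graph of $-\nu$ is a triangle with base $[a,b]$ and height $m_*\delta$. So $\int\nu^2dt=\frac13m_*^2\delta^2\ell+O(\e^4)$. Inserting \eqref{26} and $m_*=A_*/(2B_*)$, we get

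\begin{theorem}\label{t3}
Near any point of the AT line, for $\e=\alpha-1>0$,
$$
\Frs-F=\frac{\e^3}{12\,\beta^6A_*(2B_*-A_*)}+O(\e^4),
$$
$$
q_+-q_-=\frac{\e}{\beta^4A_*(1-m_*)}+O(\e^2),\qquad w_-=m_*+O(\e),\qquad w_+=1-m_*+O(\e).
$$
\end{theorem}

By \eqref{27} the function $\Frs-F_+$ is smooth, and by Theorem~\ref{t3} it vanishes to third order at $\e=0$. Hence it equals $\kappa\e^3$, where $\kappa$ is smooth and takes the stated value on the line.
For $\e\le0$ we have $F=\Frs$ by Proposition~\ref{pL}.a), and $0<A_*<2B_*$ on the line by Lemma~\ref{l4}. This proves Theorem~\ref{t01}.ii).

The number $m_*$ is known in the physics literature as the breaking point of Parisi's solution on the AT line.

\section{Related results}\label{s3}

\subsection{The singular set of the free energy.}\label{s31}
The restriction $h\ne0$ in Theorem~\ref{t01}.i) cannot be dropped, even at high temperature.

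Let $0<\beta_0<1$, and assume that the SK free energy is analytic near $(\beta_0,0)$. For $\beta<1$ and $h\neq0$ we have $\alpha<1$, so $F=\Frs$ and $\partial_\beta F=\frac\beta2(1-q^2)$. Thus $q^2$ is analytic.
The equation for $q$ gives $q\le h^2/(1-\beta^2)$, and next $q=h^2/(1-\beta^2)+O(h^4)$. So $\beta^2q=h^2c^2$ with an analytic function $c(\beta,h)$, where $c(\beta,0)=\beta/\sqrt{1-\beta^2}$.
Taking $(c,h)$ as local coordinates, we see that for a fixed $c>0$ the function
$$
h\mapsto q=\E\tanh^2\big(h(1+cz)\big)
$$
is analytic at $h=0$. Its Taylor coefficient of order $2j$ is that of $\tanh^2$, multiplied by $\E(1+cz)^{2j}\ge c^{2j}(2j-1)!!$. As $\tanh^2$ is not entire, this series diverges, which is a contradiction.

For $\beta>1$, by the preprint \cite[Theorem~3(d)]{Pei},
$$
F(\beta,h)=F(\beta,0)+\frac{h^2}{2\beta}-C_\beta|h|^{10/3}(1+o(1))\quad\text{as } h\to0,\qquad C_\beta>0 .
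$$
The set where $F$ is not analytic is closed, so it also contains the point $(1,0)$. Together with Theorem~\ref{t01} this gives

\begin{theorem}\label{t4}
In the half-plane $\beta>0$ the SK free energy fails to be jointly real-analytic in $(\beta,h)$ exactly on the axis $h=0$ and on the curves $\alpha(\beta,|h|)=1$.
\end{theorem}

\subsection{Parisi's function and the susceptibility.}\label{s32}
Parisi's function $q(x)$ is the inverse of the distribution function of $\mu$. In the glass phase of the SK model with $h>0$ the density $\rho$ is positive by Proposition~\ref{pL}, and is analytic by Theorem~\ref{t2}.
So $q(x)$ is analytic between its two plateaus, that is, for $w_-<x<1-w_+$.

By \cite[Proposition~1.2]{Lop26a} the AT line is the graph of a smooth function $h(\beta)$, $\beta>1$. Since $d\alpha\ne0$, it follows that $\partial_h\alpha\ne0$ on the line. By \eqref{04} the susceptibility $\partial_h^2F$ is continuous across the line and has a corner there:
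its $h$-derivative on the glass side minus that on the other side equals $-6\kappa(\partial_h\alpha)^3\ne0$.

\section{Appendix: heat equations with complex time}\label{sA}

All spaces below are complex. For holomorphic mappings of Banach spaces and the corresponding implicit function theorem see \cite[Appendices A and B]{PT}.

Let $\Sigma=\{\zeta\in\C\setminus\{0\}:|\arg\zeta|<\pi/4\}$. For $\zeta\in\Sigma$ let $\cH_\zeta$ be the convolution with $(2\pi\zeta)^{-1/2}e^{-x^2/(2\zeta)}$. On each of the spaces $C^k_b$ and $L^1$ these operators are holomorphic in $\zeta$,
converge strongly to the identity as $\zeta\to0$, and satisfy
\begin{equation}\label{a1}
\|\cH_\zeta\|\le C,\qquad\|\partial_x\cH_\zeta\|\le C|\zeta|^{-1/2}.
\end{equation}
Given $\ell\in\Sigma$, $m\in C[0,1]$, $v_1\in C^k_b$ and $p_0\in L^1$, consider the equations
\begin{align}
v(\tau)&=\cH_{\ell(1-\tau)}v_1+\frac\ell2\int_\tau^1m(\tau')\,\partial_x\cH_{\ell(\tau'-\tau)}\big(v(\tau')^2\big)\,d\tau',\label{a2}\\
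p(\tau)&=\cH_{\ell\tau}p_0-\ell\int_0^\tau m(\tau')\,\partial_x\cH_{\ell(\tau-\tau')}\big(v(\tau')p(\tau')\big)\,d\tau'\label{a3}
\end{align}
for $v\in C([0,1];C^k_b)$ and $p\in C([0,1];L^1)$.

A Volterra operator on $[0,1]$ whose kernel has norm $\le C|\tau-\tau'|^{-1/2}$ has zero spectral radius, since its square has a bounded kernel. So by \eqref{a1} eq.~\eqref{a2} has at most one solution,
and for a given $v$ the linear equation \eqref{a3} has exactly one. For the same reason the latter is unique among all bounded measurable $L^1$-valued solutions.

If $\gamma\in\cG$ and $\gamma(a+\ell\tau)=m(\tau)$ with $a,\ell>0$, then \eqref{a2} and \eqref{a3} are Duhamel's forms of \eqref{11} and of the Fokker--Planck equation $p_t=\frac12p_{xx}-\gamma(vp)_x$ on the block $[a,a+\ell]$.
So for $v_1=v(a+\ell)$ and $p_0=p(a)$ their solutions are the functions $v$ and $p$ of Section~\ref{s11}. In particular, $p(t)$ is $L^1$-continuous for $t>0$.

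\begin{lemma}\label{lA1}
i) If \eqref{a2} is solvable for some data $(\ell,m,v_1)$, then it is solvable for all nearby data, and $v$ is a holomorphic function of them. The solution of \eqref{a3} is holomorphic in $(\ell,m,v,p_0)$.

ii) For any $k$ and $K$ there are $r,C>0$ such that \eqref{a2} and \eqref{a3} are solvable whenever $|\ell|<r$, $\|m\|<2$, $\|v_1\|_{C_b^k}<K$ and $\|p_0\|_{L^1}<K$, and then
\begin{equation}\label{a4}
\|v(\tau)-\cH_{\ell(1-\tau)}v_1\|_{C^k_b}+\|p(\tau)-\cH_{\ell\tau}p_0\|_{L^1}\le C|\ell|^{1/2},\qquad0\le\tau\le1 .
\end{equation}
\end{lemma}
\begin{proof}
The space $C^k_b$ is an algebra and acts on $L^1$ by multiplication. So by \eqref{a1} the right-hand sides of \eqref{a2} and \eqref{a3} are locally bounded, and are continuous polynomials in all the arguments except $\ell$.
They are holomorphic in $\ell$ for each $\tau$, and by Cauchy's estimates the difference quotients converge uniformly in $\tau$. Hence they are holomorphic mappings.
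Their differentials in $v$ and in $p$, respectively, are Volterra operators as above. So i) follows from the implicit function theorem.

On bounded sets the integral terms and their Lipschitz constants are $O(|\ell|^{1/2})$. So ii) follows from the contraction principle.
\end{proof}

\begin{lemma}\label{lA2}
Let $E$ be a Banach space, $O$ a domain in $\C^n$, and $\cN:O\times\{m\in E:\|m\|<2\}\to E$ a holomorphic mapping. Assume that $\|\cN-m^0\|\le1/4$ for some $m^0\in E$ with $\|m^0\|\le1$.
Then for each $c\in O$ the mapping $\cN(c,\cdot)$ has a unique fixed point in the ball $\|m\|\le3/2$, and this point is holomorphic in $c$.
\end{lemma}
\begin{proof}
The mapping sends this ball to itself, and by Cauchy's estimate $\|d_m\cN\|\le1/2$ on it. The fixed point is the uniform limit of the iterates of $m^0$, which are holomorphic in $c$.
\end{proof}

\begin{thebibliography}{Lop26b}

\bibitem[AC15a]{AC15a}
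A.~Auffinger and W.-K. Chen, \emph{On properties of Parisi measures}, Probab. Theory Related Fields \textbf{161} (2015), 817--850.

\bibitem[AC15b]{AC15b}
A.~Auffinger and W.-K. Chen, \emph{The Parisi formula has a unique minimizer}, Comm. Math. Phys. \textbf{335} (2015), 1429--1444.

\bibitem[Ang90]{Ang}
S.~Angenent, \emph{Nonlinear analytic semiflows}, Proc. Roy. Soc. Edinburgh Sect. A \textbf{115} (1990), 91--107.

\bibitem[AT78]{AT}
J.~R.~L. de~Almeida and D.~J. Thouless, \emph{Stability of the Sherrington--Kirkpatrick solution of a spin glass model}, J. Phys. A \textbf{11} (1978), 983--990.

\bibitem[Che17]{Che}
W.-K. Chen, \emph{Variational representations for the Parisi functional and the two-dimensional Guerra--Talagrand bound}, Ann. Probab. \textbf{45} (2017), 3929--3966.

\bibitem[CRT03]{CRT}
A.~Crisanti, T.~Rizzo and T.~Temesv\'ari, \emph{On the Parisi--Toulouse hypothesis for the spin glass phase in mean-field theory}, Eur. Phys. J. B \textbf{33} (2003), 203--207.

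\bibitem[Gue03]{Gue}
F.~Guerra, \emph{Broken replica symmetry bounds in the mean field spin glass model}, Comm. Math. Phys. \textbf{233} (2003), 1--12.

\bibitem[JT16]{JT16}
A.~Jagannath and I.~Tobasco, \emph{A dynamic programming approach to the Parisi functional}, Proc. Amer. Math. Soc. \textbf{144} (2016), 3135--3150.

\bibitem[JT17]{JT17}
A.~Jagannath and I.~Tobasco, \emph{Some properties of the phase diagram for mixed $p$-spin glasses}, Probab. Theory Related Fields \textbf{167} (2017), 615--672.

\bibitem[KN12]{KN}
S.~Kuksin and N.~Nadirashvili, \emph{Analyticity of solutions for quasilinear wave equations and other quasilinear systems}, arXiv preprint (2012).

\bibitem[Lop26a]{Lop26a}
P.~Lopatto, \emph{Replica symmetry up to the de Almeida--Thouless line in the Sherrington--Kirkpatrick model}, arXiv:2604.11921 (2026).

\bibitem[Lop26b]{Lop26b}
P.~Lopatto, \emph{Parisi measure of the Sherrington--Kirkpatrick model with external field}, arXiv:2610.00127 (2026).

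\bibitem[Pan08]{Pan08}
D.~Panchenko, \emph{On differentiability of the Parisi formula}, Electron. Commun. Probab. \textbf{13} (2008), 241--247.

\bibitem[Pan14]{Pan14}
D.~Panchenko, \emph{The Parisi formula for mixed $p$-spin models}, Ann. Probab. \textbf{42} (2014), 946--958.

\bibitem[Pei26]{Pei}
Y.~R. Pei, \emph{Upper deviations of the Sherrington--Kirkpatrick free energy: the fifth-order law and the onset of constrained Parisi measures}, arXiv:2610.06480 (2026).

\bibitem[PT80]{PaT}
G.~Parisi and G.~Toulouse, \emph{A simple hypothesis for the spin glass phase of the infinite-ranged SK model}, J. Physique Lett. \textbf{41} (1980), L361--L364.

\bibitem[PT87]{PT}
J.~P{\"o}schel and E.~Trubowitz, \emph{Inverse Spectral Theory}, Academic Press, Boston, 1987.

\bibitem[Tal06a]{Tal06a}
M.~Talagrand, \emph{The Parisi formula}, Ann. of Math. \textbf{163} (2006), 221--263.

\bibitem[Tal06b]{Tal06b}
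M.~Talagrand, \emph{Parisi measures}, J. Funct. Anal. \textbf{231} (2006), 269--286.

\bibitem[Tal11]{Tal11}
M.~Talagrand, \emph{Mean Field Models for Spin Glasses, Volume I}, Springer-Verlag, Berlin, 2011.

\bibitem[Ton02]{Ton}
F.~L. Toninelli, \emph{About the Almeida--Thouless transition line in the Sherrington--Kirkpatrick mean-field spin glass model}, Europhys. Lett. \textbf{60} (2002), 764--767.

\end{thebibliography}
\end{document}
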